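# APOLAR IDEALS AND THE GENUS OF CURVES ON VERY GENERAL SURFACES

Claude

*Autonomous unpublished manuscript*

ABSTRACT: We prove that every integral curve $C$ of geometric genus $g$ on a very general surface of degree $d\ge5$ in $\mathbb P^3$ satisfies $2g-2>(d-4-180/d)\deg C$. For large $d$ the coefficient thus approaches that of the canonical class, whereas the bounds of Xu and of Coskun and Riedl have coefficients $d-5$ and $d-5+1/d$. We also prove that $2g-2\ge(d-9/2)\deg C$, which improves those bounds in every degree.

## 1. INTRODUCTION

On a smooth complex surface $S$, the adjunction formula computes the arithmetic genus of a curve from its class. The geometric genus is much harder to control, since the class says little about how singular the curve can be. For surfaces of general type one expects the geometric genus to grow at least linearly with the degree, apart from finitely many exceptions. The following notion is due to Demailly [D].

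**Definition (1.1).** A projective variety is *algebraically hyperbolic* if, for some $\epsilon>0$, the inequality $2g-2\ge\epsilon\deg C$ holds for all its integral curves $C$, where $g$ denotes the geometric genus.

Let $S\subset\mathbb P^3$ be a surface of degree $d\ge5$ which is *very general*, that is, outside a countable union of proper closed subsets of the parameter space. By the Noether-Lefschetz theorem every curve $C\subset S$ is a complete intersection of type $(d,k)$ for some $k$. Clemens [Cl] proved that $2g-2\ge(d-5)\deg C$ (see also Ein [E] and Voisin [V]). Xu [X] made the inequality strict, and Chiantini and Lopez [CL, Theorem (1.2)] derived Xu's bound from the theory of focal loci. Coskun and Riedl [CR1] then obtained
$$2g-2\ \ge\ \Big(d-5+\frac1d\Big)\deg C,$$
and with it the algebraic hyperbolicity of the very general quintic. Their method has since led to the classification of the algebraically hyperbolic very general hypersurfaces and complete intersections (see [CR2], [LZ], [S]). For curves of arbitrary degree on $S$, their inequality is the best we know of.

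All these bounds fall short of the canonical degree $K_S\cdot C=(d-4)dk$ by at least $(d-1)k$. Our main result replaces the factor $d-1$ with an absolute constant.

**Theorem (1.2).** *Let $S\subset\mathbb P^3$ be a very general surface of degree $d\ge5$ and let $C\subset S$ be an integral curve of degree $dk$ and geometric genus $g$. Then*
$$2g-2\ >\ K_S\cdot C-180\,k\ =\ \Big(d-4-\frac{180}{d}\Big)\deg C.$$

In particular $K_S\cdot C\le(1+O(d^{-2}))(2g-2)$, uniformly in $C$ and with no exceptional curves. In the final remark of [CR1] it is observed that a positive answer to a question on scrolls would give an error term of about $k\sqrt d$. For large $d$, Theorem (1.2) is stronger than that conditional bound.

In low degree the following simpler estimate is better.

**Theorem (1.3).** *With the same hypotheses, $2g-2\ge(d-\frac92)\deg C$.*

Let $\epsilon_d$ be the largest constant that works in Definition (1.1) for $S$. Tritangent plane sections have genus $\frac12(d-1)(d-2)-3$ (see [X]), so we obtain
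$$d-4-\min\Big\{\frac12,\frac{180}d\Big\}\ \le\ \epsilon_d\ \le\ d-3-\frac6d .$$
For the quintic this reads $\frac12\le\epsilon_5\le\frac45$, the previous lower bound being $\frac15$. We do not determine $\epsilon_d$, nor do we decide whether $2g-2\ge K_S\cdot C$ always holds for $d\ge6$.

Our starting point is the characteristic map of [CL], restricted to a kernel bundle as in [Cl], [E], [V]. It attaches to each point of $C$ a linear functional on forms of degree $d$. The *linear* forms apolar to this functional give the lines and planes studied in [V], [ClR], [CR1], [LZ]. We use instead the whole apolar ideal. If the normal bundle of $C$ is too negative, we show that this ideal defines a finite scheme. We then construct a second surface on which $C$ is smooth and has large self-intersection, and reach a contradiction with the Hodge index theorem.

## 2. SOME PROPERTIES OF THE CHARACTERISTIC MAP

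Set $V_j=H^0(\mathcal O_{\mathbb P^3}(j))$. Curves in $\mathbb P^3$ form countably many families, so it is enough to prove the theorems in the following standard setting (cf. [CR1, §2]). We are given an irreducible variety $B$ with an étale map $B\to V_d$, $b\mapsto F_b$, a smooth projective family of connected curves $\mathcal C\to B$, and a morphism $p:\mathcal C\to\mathbb P^3$ which maps the fiber over $b$ birationally onto a curve in $\{F_b=0\}$. We fix a very general $b$, and write $C$ for the fiber, $g$ for its genus, $F=F_b$ and $S=\{F=0\}$.

On $C$ put
$$L=p^*\mathcal O(1),\qquad e=\deg L,\qquad M_j=\ker(V_j\otimes\mathcal O_C\to L^j).$$
Thus $\deg M_j=-je$ and $M_1V_{j-1}=M_j$. Let $E$ and $N$ be the quotients of $p^*T_{\mathbb P^3}/T_C$ and $p^*T_S/T_C$ by their torsion. We have
$$0\to N\to E\xrightarrow{\,dF\,}L^d\to0,\qquad \deg N\le 2g-2-(d-4)e .$$
Set $\nu=-\deg N$. We have to prove that $\nu<180e/d$ and that $\nu\le e/2$. **From now on we assume $\nu>0$**, and we put $\rho=e/\nu$.

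Since $T_{\mathcal C}|_C/T_C=V_d\otimes\mathcal O_C$, the differential of $p$ induces the *characteristic map*
$$\chi:V_d\otimes\mathcal O_C\to E .$$
Differentiating $F_b(p)=0$ gives $dF(\chi(G))=-G$. Hence $\chi$ restricts to a map $\varphi:M_d\to N$.

**Proposition (2.1).** *The maps $\chi$ and $\varphi$ are surjective, $\chi(F)=0$, and $\varphi(M_1\cdot\partial F/\partial x_j)=0$ for all $j$.*

*Proof:* As $H^0(N)=0$, the section $\chi(G)$ is the only section of $E$ lying over $-G$. Therefore $\chi(F)=0$, and $\chi(x_i\,\partial F/\partial x_j)$ is the class of the vector field $-x_i\,\partial/\partial x_j$. These fields generate $T_{\mathbb P^3}$, and all the assertions follow. ∎

Let $\mathbb K$ be the function field of $C$. We regard $p$ also as a $\mathbb K$-point of $\mathbb P^3$, and the generic fiber of a subsheaf of $V_j\otimes\mathcal O_C$ as a space of forms over $\mathbb K$.

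**Definition (2.2).** For $j\le d$, multiplication followed by $\varphi$ defines subbundles
$$I_j=\ker(M_j\to V_{d-j}^*\otimes N),\qquad J_j=\ker(V_j\otimes\mathcal O_C\to M_{d-j}^*\otimes N).$$
We call $I=\bigoplus I_j$ the *apolar ideal*, and we write $\mathbf V(I_j)\subset\mathbb P^3_{\overline{\mathbb K}}$ for the zero locus of the generic fiber of $I_j$.

Note that $V_1I_j\subset I_{j+1}$ and $V_1J_j\subset J_{j+1}$. In particular the loci $\mathbf V(I_j)$ decrease as $j$ grows.

**Lemma (2.3).** *Let $\mathcal A$ be a subsheaf of $V_j\otimes\mathcal O_C$.*

*(a) Every quotient of $\mathcal A$ has degree at least $\deg\mathcal A$.*

*(b) If $\mathcal A\subset M_j$, then $\operatorname{rk}\big(\mathcal A/(\mathcal A\cap I_j)\big)\le-\deg\mathcal A/\nu$.*

*(c) If $\mathcal A\subset M_j$ is semistable of slope greater than $-\nu$, then $\mathcal A\subset I_j$.*

*Proof:* Subsheaves of a trivial bundle have degree at most $0$, which gives (a). The sheaf $\mathcal A/(\mathcal A\cap I_j)$ embeds in a direct sum of copies of $N$, so it is zero or has slope at most $-\nu$. This gives (c) and, together with (a), also (b). ∎

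Since $\varphi\neq0$, we have $I_1\ne M_1$. So (b) applied to $M_1$ gives $\rho\ge1$, which is Clemens' bound.

We will use the following theorem of Chen [Ch], in the form given by Pacienza and Rousseau [PR].

**Theorem (2.4).** *Let $S\subset\mathbb P^3$ be very general of degree $d\ge7$, and let $Z\not\subset S$ be an integral curve of geometric genus $g(Z)$. If $i$ is the number of distinct points of the normalization of $Z$ that map to $S$, then $2g(Z)-2+i\ge(d-6)\deg Z$.*

We also use Nadel's vanishing theorem [L, Theorem 9.4.8]. If $\Theta$ is an effective $\mathbb Q$-divisor on a smooth projective variety $\Sigma$, with multiplier ideal $\mathcal J(\Theta)$, and $D$ is a divisor such that $D-\Theta$ is nef and big, then $H^1(\mathcal O(K_\Sigma+D)\otimes\mathcal J(\Theta))=0$. Finally, on a curve, a semistable bundle has semistable symmetric powers, and its $\mathbb Q$-twists of nonnegative slope are nef [L, §6.4].

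## 3. THE ZERO LOCUS OF THE APOLAR IDEAL

In this section we show that, if $\rho$ is small compared with $d$, then $\varphi$ is supported on a finite scheme cut out in low degree. The idea is that a curve in $\mathbf V(I_j)$ has low degree, so by Theorem (2.4) it meets $S$ transversally at most of its intersection points. A vanishing argument then produces an apolar form that does not contain the curve.

**Proposition (3.1).** *Assume $d\ge22\rho$, and set $c_0=\lfloor2\rho\rfloor$ and $c=\lfloor5\rho\rfloor$. Then $\dim\mathbf V(I_{c_0})\le1$ and $\mathbf V(I_c)$ is finite.*

*Proof:* We will only use the morphism $p:C\to S$ and the map $\varphi$. We may therefore replace $C$ by a finite cover, which changes neither $\rho$ nor the loci $\mathbf V(I_j)$.

*Step 1: cones.* For $o\in\mathbb P^3(\mathbb C)\setminus p(C)$, let $V_j^o\subset V_j$ be the space of equations of cones with vertex $o$. Put $M_j^o=M_j\cap(V_j^o\otimes\mathcal O_C)$ and $I_j^o=I_j\cap M_j^o$. The bundle $M_j^o$ has rank $j(j+3)/2$ and degree $-je$, so Lemma (2.3)(b) gives
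$$\operatorname{rk}(M_j^o/I_j^o)\le j\rho. \tag{1}$$
Hence $I^o_{c_0}\ne0$, and $\mathbf V(I_{c_0})$ lies on a cone with vertex $o$. A surface in $\mathbf V(I_{c_0})$ would be a component of this cone, so it would contain $o$. As the points $o$ are Zariski dense in $\mathbb P^3_{\overline{\mathbb K}}$, there is no such surface.

Suppose now that $\mathbf V(I_c)$ contains an integral curve $Z$, of degree $\delta$. After a finite base change, $Z$ is defined over $\mathbb K$, and so are the points of its normalization lying over $p$, if there are any. For general $o$, the cone over $Z$ with vertex $o$ has an irreducible equation $P_o$ of degree $\delta$. This equation spans a line subbundle $\mathcal P_o\subset V^o_\delta\otimes\mathcal O_C$.

The form $P_o$ divides every element of $I_j^o$ for $j\le c$. Thus $\delta\le c_0\le2\rho$, and (1) gives
$$c\rho\ \ge\ \frac{c(c+3)}2-\binom{c-\delta+2}{2}\ =\ \frac{\delta(2c+3-\delta)}2-1\ \ge\ \delta\Big(c+\frac12-\rho\Big)\ \ge\ \frac45\,c\delta .$$
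So $4\delta\le5\rho$, and therefore
$$4\delta\le c. \tag{2}$$

*Step 2: for general $o$ we have*
$$\deg\mathcal P_o>-\tfrac25\nu,\qquad \mathcal P_o\subset I_\delta,\qquad p\in Z. \tag{3}$$
Let $\mathcal U$ be the maximal destabilizing subsheaf of $M^o_c$. Its slope is at least $-2e/(c+3)>-\frac25\nu$, so $\mathcal U\subset I^o_c$ by Lemma (2.3)(c). Write $\mathcal U=\mathcal P_o^{\,l}\cdot\mathcal U'$ with $l\ge1$ maximal, where $\mathcal U'\cong\mathcal U\otimes\mathcal P_o^{-l}$ is a subsheaf of $V^o_{c-l\delta}\otimes\mathcal O_C$. Both $\mathcal P_o$ and $\mathcal U'$ have slope at most $0$, hence both have slope greater than $-\frac25\nu$.

If $P_o(p)\neq0$, then $\mathcal U'\subset M^o_{c-l\delta}$. Lemma (2.3)(c) then gives $\mathcal U'\subset I^o_{c-l\delta}$, against the maximality of $l$. Hence $P_o(p)=0$, and the same lemma gives $\mathcal P_o\subset I_\delta$. Since $P_o(p)=0$ for general $o$, we have $p\in Z$.

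*Step 3: adjoint forms.* Let $\Sigma$ be a resolution of the closure of $Z$ in $\mathbb P^3\times C$, with projection $\pi:\Sigma\to C$. Its generic fiber is the normalization $\widetilde Z$ of $Z$, and $\pi$ has a section $\Pi$ lying over the graph of $p$. Write $H$ for the pull-back of the hyperplane class, $\Phi$ for the class of a fiber, and $\omega=\omega_{\Sigma/C}$.

Choose two general vertices, call $\mathcal P_1,\mathcal P_2$ the corresponding line bundles, and put $\mathcal P=\mathcal P_1\otimes\mathcal P_2$. They define two distinct irreducible hypersurfaces in $\mathbb P^3\times C$. These meet in a complete intersection surface $\Sigma'$, which is smooth at the generic point of $Z$ and has dualizing sheaf $\omega_C\otimes\mathcal P^{-1}(2\delta-4)$. By the Koszul resolution, the direct image of $\mathcal O_{\Sigma'}(j)$ on $C$ is
$$\mathcal R_j=(V_j\otimes\mathcal O_C)/(\mathcal P_1V_{j-\delta}+\mathcal P_2V_{j-\delta}).$$
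The trace map of $\Sigma\to\Sigma'$ therefore gives maps
$$\tau_j:\ \pi_*\,\omega\big((j-2\delta+4)H\big)\otimes\mathcal P\longrightarrow\mathcal R_j ,$$
which commute with multiplication by forms.

On the generic fiber, the trace followed by pull-back to $\widetilde Z$ is a nonzero $\mathcal O_Z$-linear map between line bundles on $\widetilde Z$. Such a map is $\mathcal O_{\widetilde Z}$-linear. So the pull-back of $\tau_j(s)$ to $\widetilde Z$ is $s$ times a fixed nonzero regular section. In particular, $\tau_j(s)$ does not vanish identically on $Z$ if $s\ne0$, and it vanishes at $p$ if $s$ vanishes on $\Pi$.

*Step 4: vanishing.* Since $\delta<d$, the Noether-Lefschetz theorem shows that $F$ does not vanish identically on $Z$. It thus defines an effective divisor $D_1\sim dH$ on $\Sigma$, with $D_1\ge\Pi$.

The bundle $M^o_\delta/\mathcal P_o$ embeds in $\pi_*\mathcal O(\delta H-\Pi)$. It has rank at least $\delta^2/2$ and degree at least $-\delta e$, so its maximal destabilizing subsheaf $\mathcal W$ has slope at least $-2e/\delta$. Let $D_2\ge\Pi$ be the divisorial part of the zero scheme of $\pi^*\mathcal W\to\mathcal O(\delta H)$. Then $\pi^*\mathcal W\to\mathcal O(\delta H-D_2)$ is surjective outside a finite set, and hence $\delta H-D_2+(2e/\delta)\Phi$ is nef.

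Put $\theta=2\delta/(d-\delta)\in(0,1)$ and $\Theta_0=(1-\theta)D_1+\theta D_2$. Then
$$(d-2\delta)H+\frac{4e}{d-\delta}\,\Phi-\Theta_0\ \equiv\ \theta\Big(\delta H-D_2+\frac{2e}{\delta}\,\Phi\Big)$$
is nef. The coefficient $\kappa$ of $\Pi$ in $\Theta_0$ is at least $1$, and we set $\Theta=\Theta_0/\kappa$. By (3) and the inequality $d-\delta\ge20\rho$,
$$\deg(\mathcal P\otimes N^{-1})>\frac\nu5\ge\frac{4e}{d-\delta}.$$
Hence $(d-2\delta+4)H+\pi^*(\mathcal P\otimes N^{-1})-\Theta$ is the sum of a nef class and of positive multiples of $H$ and $\Phi$. So it is nef and big. Define
$$\mathcal M=\pi_*\Big(\omega\big((d-2\delta+4)H\big)\otimes\mathcal J(\Theta)\Big)\otimes\mathcal P .$$
Nadel vanishing and the Leray spectral sequence give $H^1(C,\omega_C\otimes N^{-1}\otimes\mathcal M)=0$. By Serre duality, $\operatorname{Hom}(\mathcal M,N)=0$.

On $\widetilde Z$ the multiplier ideal is $\mathcal O(-\lfloor\Theta\rfloor)$, and $\lfloor\Theta\rfloor\ge\Pi$. So $\tau_d(\mathcal M)$ lies in the image of $M_d$ in $\mathcal R_d$. By (3) the map $\varphi$ factors through this image, and we conclude that
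$$\varphi(\tau_d(\mathcal M))=0. \tag{4}$$

*Step 5: an apolar form not containing $Z$.* Consider a point of a general fiber of $\pi$ at which $D_1$ and $D_2$ have multiplicities $\mu_1$ and $\mu_2$. The multiplicity of $\lfloor\Theta\rfloor$ there is at most $\max(\mu_1-1,0)+\mu_2$. Using Theorem (2.4) and $2g(Z)-2\le\delta^2-3\delta$, we get
$$\lfloor\Theta\rfloor\cdot\Phi\ \le\ (d\delta-i)+\delta^2\ \le\ 2g(Z)-2+6\delta+\delta^2\ \le\ 2\delta^2+3\delta .$$
Thus $(c-2\delta+4)H-\lfloor\Theta\rfloor$ has degree at least $\delta(c-4\delta+1)$ on $\widetilde Z$. This number is at least $2$, by (2) when $\delta\ge2$ and because $c\ge5$ when $\delta=1$.

By Riemann-Roch there is a nonzero section $s$ of $\omega\big((c-2\delta+4)H-\lfloor\Theta\rfloor\big)$ on $\widetilde Z$. Let $P$ be a form of degree $c$ over $\mathbb K$ representing $\tau_c(s)$. Then $P(p)=0$, and $\varphi(PV_{d-c})=0$ by (4). So $P$ belongs to the generic fiber of $I_c$. But $P$ does not vanish on $Z$, a contradiction. ∎

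**Proposition (3.2).** *Assume $d\ge22\rho$ and set $a=2c_0+c-3$, so that $a<9\rho$. Then the evaluation map $J_a\to L^a$ is nonzero, and its zero divisor has degree less than $2ae$.*

*Proof:* By Proposition (3.1), the generic fiber of $I$ contains a regular sequence of degrees $c_0,c_0,c$. It defines a finite scheme $W\ni p$ over $\mathbb K$. Choose $x\in V_1$ vanishing at no point of $W$. For $j\ge a$, the map $P\mapsto P/x^j$ identifies the forms of degree $j$, modulo the regular sequence, with the Artin ring $\mathcal O_W$.

In this way $\varphi$ becomes a linear functional on the maximal ideal $\mathfrak m\subset\mathcal O_W$ of $p$. Put $a'=d-a$, so that $a'\ge a$. For $a\le j\le a'$, the generic fiber of $J_j$ is the preimage of the ideal
$$\mathfrak j=\{u\in\mathcal O_W:\ \varphi(u\mathfrak m)=0\}.$$

Let $\mathcal Q_j=(V_j\otimes\mathcal O_C)/J_j$. The sheaf $\mathcal Q_{a'}$ is a nonzero subsheaf of $M_a^*\otimes N$, and $M_a^*$ is globally generated of degree $ae$. Hence $\deg\mathcal Q_{a'}<ae$. Multiplication by $x^{a'-a}$ is a map $\mathcal Q_a\to\mathcal Q_{a'}$ which is generically bijective, so $\deg\mathcal Q_a<ae$ as well. By Lemma (2.3)(a), every quotient of $J_a$ or of $J_{a'}$ has degree greater than $-ae$. It therefore only remains to prove that $\mathfrak j\not\subset\mathfrak m$.

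Suppose $\mathfrak j\subset\mathfrak m$. Then $J_{a'}\subset M_{a'}$, and $\varphi$ induces a map
$$J_{a'}\otimes\big((V_a\otimes\mathcal O_C)/M_a\big)\to N,$$
that is, a map $J_{a'}\to N\otimes L^{-a}$. Its target has degree less than $-ae$, so the map is zero. This means that $\varphi(\mathfrak j)=0$. Consequently $u\mathfrak m\subset\mathfrak j$ implies $u\in\mathfrak j$, so $\mathfrak m$ is not an associated prime of $\mathcal O_W/\mathfrak j$. As $\mathcal O_W$ is Artinian, this contradicts $\mathfrak j\subset\mathfrak m$. ∎

## 4. THE GENUS OF CURVES VIA THE HODGE INDEX THEOREM

So far we have worked on a single fiber. We now use the fact that $\chi$ is the derivative of an actual family. The construction below is a form of projective biduality, in the spirit of Voisin's integrability argument [V]. Assertion (ii) in the proof is the usual computation of tangent spaces to catalecticant loci (cf. [IK]).

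**Proposition (4.1).** *Let $d\ge14$ and $1\le a\le d/2$. If the evaluation map $J_a\to L^a$ is nonzero, then its zero divisor has degree greater than $de/10$.*

*Proof:* The objects of Section 2 are defined on a dense open subset of $\mathcal C$. Since $b$ is very general, Proposition (2.1) and the condition $J_a\not\subset M_a$ hold at a general point $y\in\mathcal C$. We may also assume that $b$ is general with respect to the constructions that follow, as only finitely many values of $a$ are possible.

*Step 1: a canonical extension of $\varphi$.* At a general $y$, choose $P\in J_a$ with $P(p)\ne0$. As $\chi(PM_{d-a})=0$, the space $E_0=\chi(PV_{d-a})$ is a line in $E_y$, complementary to $N_y$.

Let $x$ be a linear form with $x(p)\ne0$. For any $P'\in J_a$, the space $\chi(P'V_{d-a})$ is spanned by $\chi(P'Px^{d-2a})$, which lies in $E_0$. Therefore the functional
$$\psi_y:V_d\to E_y/E_0\cong N_y$$
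does not depend on $P$. It extends $\varphi$ and vanishes on the equation $F_y\in V_d$ attached to $y$. Moreover the fiber of $J_a$ at $y$ is $\{P':\psi_y(P'V_{d-a})=0\}$, so it depends only on $[\psi_y]$.

Let $X$ be a smooth projective model of the closure of the image of $y\mapsto(p(y),[\psi_y])$, and let $z:\mathcal C\dashrightarrow X$ be the induced map. Since $\chi$ is surjective, $X$ dominates $\mathbb P^3$. On $X$ we have two tautological quotients
$$V_d\otimes\mathcal O_X\to\mathcal O(dH),\qquad\psi:V_d\otimes\mathcal O_X\to\mathcal O(Q),$$
where $H$ is the pull-back of the hyperplane class of $\mathbb P^3$. We still write $M_d$ for the kernel of the first one.

For general $\xi=(p,[\psi])\in X$, consider the affine cone in $V_d^*$ over the fiber of $X$ above $p$. It has dimension $\dim X-2$. Let $\Lambda_\xi\subset V_d$ be the annihilator of its tangent space at $\psi$. Then $\Lambda_\xi\subset\ker\psi$, and we claim that

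(i) $F_y\in\Lambda_{z(y)}$ for general $y\in\mathcal C$;

(ii) $P^2V_{d-2a}\subset\Lambda_\xi$ for every $P$ in the fiber of $J_a$ at $\xi$.

For (i), note that $z$ is a submersion at $y$. So a tangent vector to the fiber of $X\to\mathbb P^3$ lifts to a vector $w\in T_y\mathcal C$ with $dp(w)=0$. The image $G\in V_d$ of $w$ then satisfies $\chi(G)=0$. Differentiating $\psi_y(F_y)=0$ along $w$ gives $\dot\psi(F_y)=-\psi_y(G)=0$.

For (ii), take an arc $\psi_t$ in the cone. Since $J_a$ has constant rank near $\xi$, we can extend $P$ to an arc $P_t$ with $\psi_t(P_tV_{d-a})=0$. For $G\in V_{d-2a}$, differentiating $\psi_t(P_t^2G)=0$ gives $\dot\psi(P^2G)=-2\psi(P\dot PG)=0$.

*Step 2: a second surface containing $C$.* Blowing up $X$, we may assume that $\Lambda$ and $J_a$ are subbundles of trivial bundles on $X$. We may also assume that the three nonzero maps
$$\Lambda\to\mathcal O(dH),\qquad J_a\to\mathcal O(aH),\qquad\psi:M_d\to\mathcal O(Q)$$
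have invertible images $\mathcal O(dH-\Gamma)$, $\mathcal O(aH-R)$ and $\mathcal O(Q-\Delta)$. The effective divisors so defined satisfy
$$\Delta\le\Gamma\le2R .$$
The second inequality follows from (ii). For the first, let $G$ be a local section of $\Lambda$ and let $G_0\in V_d$. Then $G(p)G_0-G_0(p)G$ lies in $M_d$, and $\psi$ sends it to $G(p)\psi(G_0)$.

Let $\Lambda_0$ be the kernel of $\Lambda\to\mathcal O(dH-\Gamma)$. The total spaces $\Lambda_0\subset\Lambda\subset X\times V_d$ are smooth and irreducible, of dimensions $\dim V_d+1$ and $\dim V_d+2$. By (i), $y\mapsto(z(y),F_y)$ is a rational map $\mathcal C\dashrightarrow\Lambda_0$. It is generically finite, hence dominant.

It follows that the fibers of $\Lambda_0$ and $\Lambda$ over our general $F$ are smooth and projective, of pure dimensions $1$ and $2$. Since $p|_C$ is birational onto its image, $z$ identifies $C$ with a connected component of the first fiber. Let $T$ be the component of the second fiber that contains $C$. By generality, neither $T$ nor $C$ lies in the support of $R$.

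We restrict all divisors to $T$, keeping their names. On the total space $\Lambda$, the tautological section of $\mathcal O(dH)$ has divisor $\Lambda_0+\Gamma$. Hence on $T$
$$dH\sim C+C'+\Gamma, \tag{5}$$
where $C'$ is effective, possibly zero, and disjoint from $C$.

*Step 3: intersection numbers on $T$.* The classes $H$ and $Q$ are nef. Put $q=Q\cdot C$ and $u=H\cdot\Delta\ge0$.

The line bundle $\mathcal O(Q)|_C$ is a quotient of $E$, hence of $L^{\oplus4}$ by the Euler sequence. The line bundle $\mathcal O(Q-\Delta)|_C$ is the quotient $N$ of $M_d$. Therefore
$$q\ge e,\qquad\Delta\cdot C=q+\nu .$$
On the support of $\Delta$ the map $\psi$ kills $M_d$, so it induces there an isomorphism $\mathcal O(dH)\cong\mathcal O(Q)$. Thus
$$Q\cdot\Delta=du .$$
Finally, $M_d(H)$ is a quotient of a sum of copies of the pull-back of $\Omega_{\mathbb P^3}(2)$, so it is globally generated. Hence the class $A=Q+H-\Delta$ is nef, and $A\cdot C=e-\nu$.

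*Step 4: the contradiction.* The degree of the zero divisor in the statement is $R\cdot C$. Suppose that $R\cdot C\le de/10$. Then (5) gives
$$C^2=de-\Gamma\cdot C\ge\tfrac45\,de .$$
Intersecting (5) with $H$, and using the Hodge index inequality $(H^2)(C^2)\le e^2$, we find
$$H^2\ge\frac ed,\qquad u\le H\cdot\Gamma\le dH^2-e\le\frac e4 .$$

Set $t=C^2/4e$, so that $t\ge d/5\ge8/3$. By the Hodge index theorem, any two nef classes $A,A'$ satisfy $(A\cdot A')\,C^2\le2(A\cdot C)(A'\cdot C)$. As $A^2\ge0$, we get
$$(d+1)u-\Delta^2=A\cdot\Delta\le A\cdot(Q+H)\le\frac{2(e-\nu)(q+e)}{C^2}\le\frac qt .$$
In particular $\Delta^2\ge du-q/t$. Since $tq\ge C^2/4$, it follows that
$$(C+t\Delta)^2=C^2+2t(q+\nu)+t^2\Delta^2\ >\ C^2+tq+t^2du\ \ge\ de+t^2du .$$
On the other hand, the Hodge index theorem also gives
$$(C+t\Delta)^2\le\frac{(e+tu)^2}{H^2}\le de+2tdu+\frac{t^2du^2}{e}\le de+\Big(2t+\frac{t^2}4\Big)du\le de+t^2du,$$
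where the last step uses $t\ge8/3$. This contradiction ends the proof. ∎

*Proof of Theorem (1.2):* Suppose that $\nu\ge180e/d$, that is, $d\ge180\rho$. Since $\rho\ge1$, we have $d\ge180$. By Proposition (3.2) there is an integer $a<9\rho\le d/20$ such that $J_a\to L^a$ is nonzero, with zero divisor of degree less than $2ae<de/10$. This contradicts Proposition (4.1). Hence $\nu<180e/d=180k$, and
$$2g-2\ge(d-4)e-\nu>K_S\cdot C-180k .\qquad∎$$

For the second theorem only the linear part of the apolar ideal is needed. The scroll in the proof is the one used in [CR1]. Our improvement comes from looking at its Harder-Narasimhan filtration.

*Proof of Theorem (1.3):* We must show that $\nu\le e/2$. If $M_1/I_1$ has rank at least $2$, this is Lemma (2.3)(b). So we assume that $\mathcal A=M_1/I_1$ is a line bundle.

The globally generated rank two bundle $U=(V_1\otimes\mathcal O_C)/I_1$ defines, for each $y\in C$, a line $\ell_y$ through $p(y)$. These lines are not contained in $S$, and in particular they vary with $y$. The map $\varphi$ factors through
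$$M_d/I_1V_{d-1}=\mathcal A\otimes\operatorname{Sym}^{d-1}U,$$
and $F$ gives a nonzero section of this bundle. As the bundle also has a quotient of negative degree, it is not semistable. So $U$ is not semistable either, and there is an extension of line bundles
$$0\to U_2\to U\to U_1\to0,\qquad\sigma_2=\deg U_2>\sigma_1=\deg U_1\ge0 .$$
The quotient $U_1$ defines a point $r(y)\in\ell_y$. Since $\sigma_1+\sigma_2-e=\deg\mathcal A\le-\nu$, we have $\sigma_1<e$. Hence $r(y)\ne p(y)$ for general $y$.

Filter $\mathcal A\otimes\operatorname{Sym}^{d-1}U$ by the subbundles $\mathcal A\otimes U_2^{\,j}\cdot\operatorname{Sym}^{d-1-j}U$, for $0\le j\le d-1$. At a general $y$ this is the filtration by order of vanishing at $r(y)$ along $\ell_y$. Its graded pieces have degrees
$$m_j=-e+(j+1)\sigma_2+(d-j)\sigma_1 .$$
Let $s$ be the order of $F|_{\ell_y}$ at $r(y)$ for general $y$, and let $h$ be the largest index such that $\varphi$ is nonzero on the $h$-th step. Then $m_s\ge0$ and $m_h\le-\nu$. Hence $s>h$ and
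$$\nu\le(s-h)\sigma_2,\qquad\nu\le e-(h+1)\sigma_2 .$$
Adding these, we see that it is enough to prove $s\le2h+1$.

By Proposition (2.1), no linear combination of the partial derivatives of $F$ has order exactly $h$ at $r(y)$ along $\ell_y$. The partial derivatives have no common zero, so $h\ge1$. This settles the case $s\le3$.

Pointed lines $(r,\ell)$ in $\mathbb P^3$ form a variety of dimension $5$, and contact of order at least $5$ imposes five independent conditions on $F$. So a general $S$ has only finitely many such pointed lines. As $\ell_y$ varies, $s\le4$.

It remains to exclude the case $s=4$, $h=1$. Take coordinates in which $r=(1:0:0:0)$ and $\ell=\{x_2=x_3=0\}$. Contact of order $4$ imposes four conditions on $F|_\ell$. If $h=1$, the $1$-jets at $r$ of $(\partial F/\partial x_2)|_\ell$ and $(\partial F/\partial x_3)|_\ell$ must be linearly dependent. This is a fifth condition, involving other coefficients of $F$. Again a general $S$ has only finitely many such pointed lines, a contradiction. ∎

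**(4.2)** *Remark.* Both proofs bound the degree of the normal sheaf modulo torsion. Hence Theorems (1.2) and (1.3) remain true if one subtracts from $2g-2$ the number $\sum(m-1)$, where $m$ runs over the multiplicities of the local branches of the curve.

**(4.3)** *Remark.* We do not claim that the constant $180$ is optimal. However, our argument needs apolar cones of degree less than $d$, and inequality (1) provides them only when $\nu$ exceeds a fixed multiple of $k$. Removing the error term altogether would therefore require a further idea. It cannot be removed for $d=5$, where tritangent plane sections have $2g-2=K_S\cdot C-1$.
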